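\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amscd}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\age}{age}
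\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\RHom}{RHom}

\begin{document}
\title{Gopakumar--Vafa integrality for a Calabi--Yau orbifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any projective Calabi--Yau threefold, the numbers $n_{g,\beta}$ obtained from its Gromov--Witten invariants by the Gopakumar--Vafa formula are known to be integers.

In this paper we study these numbers for an arbitrary projective Calabi--Yau orbifold of dimension three. We show that, in every genus and every curve class, they are $p$--integral whenever the prime $p$ does not divide the orders of the stabilizers and the $p$--th power map preserves ages. The proof is algebraic and also covers the case of a manifold.

The condition on ages cannot be dropped. We construct an orbifold with a single point of type $\frac13(1,1,1)$ for which a prime $p$ occurs in a denominator if and only if $p\not\equiv1 \pmod 3$.
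\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Gopakumar--Vafa conjecture describes the denominators of the Gromov--Witten invariants of a Calabi--Yau threefold $X$. Let $N_{g,\beta}\in\QQ$ be the invariant of genus $g$ and class $\beta\neq0$. Define the numbers $n_{g,\beta}$ by
\begin{equation}\label{eq: GV}
\sum_{\beta\ne0}\sum_{g\ge0}N_{g,\beta}\lambda^{2g-2}Q^\beta
=\sum_{\beta\ne0}\sum_{g\ge0}n_{g,\beta}\sum_{j\ge1}\frac1j\Big(2\sin\frac{j\lambda}{2}\Big)^{2g-2}Q^{j\beta}.
\end{equation}
The integrality part of the conjecture states that $n_{g,\beta}\in\ZZ$ (see \cite{GV}).

For manifolds it was proved by Ionel and Parker \cite{IP} by symplectic methods. The vanishing of $n_{g,\beta}$ for large $g$ was proved in \cite{DIW}, and the correspondence with stable pairs in \cite{P}. An algebraic proof of integrality in genus zero, based on quantum K--theory, was given by Chou and Lee \cite{CL,C}.

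\subsection*{The orbifold case}
The invariants $N_{g,\beta}$, and with them $n_{g,\beta}$, are also defined when $X$ is an orbifold (cf. \cite{AGV}). Bryan and Pietromonaco introduced integer invariants of Gopakumar--Vafa type for quotients by an involution \cite{BPi1} and for local curves and surfaces with transverse $A_N$ singularities \cite{BPi2}. Their invariants are defined by sheaves, and the comparison with Gromov--Witten theory in \cite{BPi2} assumes the crepant resolution conjecture. They point out in \cite[Section~1.2]{BPi2} that no Gopakumar--Vafa formula has been proposed for a general orbifold. Even for $A_N$ singularities, the classes of curves with a component in the orbifold locus are left open there.

\subsection*{In this paper}
We determine a form of the integrality conjecture that holds for every projective Calabi--Yau orbifold. Let $r_X$ be the least common multiple of the orders of the stabilizers of $X$. Call a prime $p$ \emph{ordinary} for $X$ if $p\nmid r_X$ and
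\[
\age(a^p)=\age(a)
\]
for every element $a$ of every stabilizer. For example, all primes $p\equiv1\pmod{r_X}$ are ordinary. Denote by $\Zp\subset\QQ$ the ring of fractions with denominator prime to $p$.

\begin{theorem*}[Theorem~\ref{theorem: main} in the text]
Let $X$ be a projective Calabi--Yau orbifold of dimension three and $p$ an ordinary prime. Then $n_{g,\beta}\in\Zp$ for all $g$ and all $\beta\neq0$.
\end{theorem*}

\begin{corollary*}
If $X$ satisfies the hard Lefschetz condition, then $n_{g,\beta}\in\ZZ[1/r_X]$.
\end{corollary*}

For $r_X=1$ this gives an algebraic proof, in all genera, of the theorem of Ionel and Parker for projective Calabi--Yau threefolds.

The proof starts from the fact that the Euler characteristic of the virtual structure sheaf on a moduli space of stable maps is an integer. Kawasaki's formula expresses it through the stable maps with an automorphism. This use of Kawasaki's formula is due to Givental and Tonita \cite{GT}; see \cite{G} for higher genus and \cite{TT} for orbifolds in genus zero. The idea of deducing integrality from it is that of \cite{CL,C}. We do not evaluate the terms of the formula. We show instead that, for an ordinary $p$, the automorphisms of $p$--power order contribute a linear combination of the invariants $N_{h,\beta'}$ whose coefficients do not depend on $X$. These coefficients are then controlled by local curves, which serve as test objects also in \cite{IP,P}.

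We consider only the invariants without insertions, as in \eqref{eq: GV}. The twisted sectors enter them through the nodes of the curves. Twisted insertions and vanishing for large $g$ are not treated here.

\subsection*{The primes that are not ordinary}
One could expect that inverting $r_X$, or some other integer, always restores integrality. This is not so.

\begin{theorem*}[Theorem~\ref{theorem: example} in the text]
There is a projective Calabi--Yau orbifold with a single orbifold point, of type $\frac13(1,1,1)$, such that a prime divides the denominator of some $n_{g,\beta}$ if and only if it is not ordinary, that is, if and only if it is not congruent to $1$ modulo $3$.
\end{theorem*}

\subsection*{Organization of the paper}
Section~\ref{section: objects} contains the definitions, the statement of the main theorem and the dimension count that explains the condition on $p$. Local curves are recalled in Section~\ref{section: local curves}. In Section~\ref{section: Kawasaki} we isolate the part of Kawasaki's formula belonging to one prime. In Section~\ref{section: coverings} we describe the stable maps with an automorphism of $p$--power order. The main theorem is proved in Section~\ref{section: proof}, and Section~\ref{section: example} gives the example.

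\section{Twisted curves and Calabi--Yau orbifolds}\label{section: objects}

We work over $\CC$ and fix a prime $p$. Chow groups have complex coefficients. The coarse moduli space of a stack $Y$ is denoted by $|Y|$.

\subsection{Twisted curves}
By a \emph{twisted curve} we mean a connected proper twisted nodal curve of \cite{AV} without marked points. It has trivial stabilizers away from the nodes. At a node it is the quotient of $\{xy=0\}$ by $\mu_r$, acting by
\[
\zeta\cdot(x,y)=(\zeta x,\zeta^{b}y),\qquad b\in(\ZZ/r)^*.
\]
We consider only the curves for which every such $r$ is prime to $p$. A node is \emph{balanced} if $b=-1$. We call it \emph{$p$--balanced} if $-b$ is a power of $p$ in $(\ZZ/r)^*$. The same words are used for a curve all of whose nodes have this property.

Let $\fM$ be the stack of twisted curves, balanced or not. Its balanced part is a smooth algebraic stack in which the smooth curves are dense \cite{O}. A node that is not balanced persists in every family, because the equation $xy=t$ is then equivariant only for $t=0$. A family of curves with such nodes is obtained from a family of balanced pointed curves by identifying marking gerbes in pairs \cite[Appendix~A]{AGV}, and the choice of these identifications is \'etale over the base. Hence $\fM$ is a smooth algebraic stack. At a curve $D$ of genus $h$ with $\delta$ unbalanced nodes it has dimension $3h-3-\delta$ and tangent complex
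\[
\cT_D:=\RHom(\Omega_D,\cO_D)[1].
\]

\subsection{Twisted stable maps}
Let $Y$ be a smooth proper Deligne--Mumford stack with $|Y|$ projective and with stabilizers of order prime to $p$. We call such $Y$ a \emph{target}. A \emph{twisted stable map} is a representable map $f:D\to Y$ from a twisted curve such that $|D|\to|Y|$ is stable.

The non--constant twisted stable maps form a stack $\cK(Y)$. It is a disjoint union of proper Deligne--Mumford stacks with projective coarse spaces \cite[Theorem~1.4.1]{AV}. The maps from balanced curves of genus $g$ with class $\beta\in H_2(|Y|,\ZZ)$ form an open and closed substack $M_g(Y,\beta)$.

Let $\pi$ denote the universal curve. The complex $R\pi_*f^*T_Y$ gives the usual perfect obstruction theory of $\cK(Y)$ over $\fM$, and so a virtual class (cf. \cite[Section~4.5]{AGV}). The virtual tangent class is
\[
T^{\vir}=\cT+R\pi_*f^*T_Y .
\]

\subsection{Ordinary primes}
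A \emph{projective Calabi--Yau orbifold} $X$ is a connected smooth proper Deligne--Mumford stack of dimension three, with trivial generic stabilizer, $|X|$ projective and $\omega_X\cong\cO_X$. Its Gromov--Witten invariants are $N_{g,\beta}:=\deg[M_g(X,\beta)]^{\vir}$, and $n_{g,\beta}$ are defined by \eqref{eq: GV}.

If an element $a$ of a stabilizer acts on the tangent space with eigenvalues $e^{2\pi i\theta_j}$, $0\le\theta_j<1$, then $\age(a):=\theta_1+\theta_2+\theta_3$. Ordinary primes are defined as in the introduction.

\begin{theorem}\label{theorem: main}
If $p$ is ordinary for $X$, then $n_{g,\beta}\in\Zp$ for all $g\ge0$ and $\beta\ne0$.
\end{theorem}

The \emph{hard Lefschetz condition} requires that $\age(a)=\age(a^{-1})$ for all $a$. For $a\neq1$ both ages are positive integers with sum at most $3$. So the condition says that every $a\ne1$ has age one, and then every $p\nmid r_X$ is ordinary. This gives the corollary of the introduction.

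The condition on ages is used only in the following lemma.

\begin{lemma}\label{lemma: dimension}
Let $p$ be ordinary for $X$. Let $f:D\to X$ be a point of $\cK(X)$ such that $D$ is $p$--balanced and has $\delta$ unbalanced nodes. Then the virtual dimension of $\cK(X)$ at this point is $-\delta$.
\end{lemma}
\begin{proof}
Put $E=f^*T_X$. It has degree zero. At a node, each branch singles out the generator of $\mu_r$ that acts on it by $e^{2\pi i/r}$. Call these generators $a_1$ and $a_2$. Let $h_i$ be the genera of the components of the normalization. The normalization sequence and Riemann--Roch \cite[Theorem~7.2.1]{AGV} give
\[
\chi(D,E)=3\sum_i(1-h_i)-\sum_{\text{nodes}}\big(\age(a_1)+\age(a_2)+\dim E^{\mu_r}\big),
\]
where $E^{\mu_r}$ is the invariant part of the fibre at the node.

The node is $p$--balanced, so $a_1=(a_2^{-1})^{p^j}$ for some $j\ge 0$. Therefore $\age(a_1)=\age(a_2^{-1})$. Since $\age(a_2^{-1})+\age(a_2)=3-\dim E^{\mu_r}$, every node contributes $3$. We get $\chi(D,E)=3-3h$, where $h$ is the genus of $D$. It remains to add $\dim\fM=3h-3-\delta$.
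\end{proof}

\section{Integrality for local curves}\label{section: local curves}

Let $\Sigma$ be a smooth projective curve of genus $k$ and $L$ a line bundle with $L^2\cong\omega_\Sigma$. On $M_g(\Sigma,d)$, $d\geq 1$, put $W:=R\pi_*f^*L$. Let $\CC^*$ act on $L\oplus L$ with weights $t$ and $-t$. The invariants of this local Calabi--Yau threefold are
\[
N^{(k)}_{g,d}:=\int_{[M_g(\Sigma,d)]^{\vir}}e_{t}(-W)\,e_{-t}(-W),
\]
where $e_{\pm t}$ is the equivariant Euler class for the weight $\pm t$.

\begin{theorem}[{\cite[Corollary~7.2]{BP}}]\label{theorem: BP}
We have
\[
\exp\Big(\sum_{g,d}N^{(k)}_{g,d}\lambda^{2g-2}Q^d\Big)=\sum_{\nu}Q^{|\nu|}\prod_{\square\in\nu}\Big(2\sin\frac{h(\square)\lambda}{2}\Big)^{2k-2}.
\]
The sum is over all partitions $\nu$, and $h(\square)$ is the hook length.
\end{theorem}

Define $n^{(k)}_{g,d}$ from $N^{(k)}_{g,d}$ by \eqref{eq: GV}.

\begin{corollary}[{cf. \cite[Section~3]{IP}}]\label{corollary: local}
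All $n^{(k)}_{g,d}$ are integers, and $n^{(k)}_{g,1}=\delta_{g,k}$.
\end{corollary}
\begin{proof}
The second claim is read off from the coefficient of $Q$. For $k=0$ the Cauchy identity turns the sum into $\exp\sum_j Q^j/\big(j(2\sin(j\lambda/2))^2\big)$, which gives the first claim.

Let $k\ge1$ and $y=e^{i\lambda}$. The sum lies in $1+Q\,\ZZ[y^{\pm1}][[Q]]$ and is invariant under $y\mapsto y^{-1}$. Write it as $\prod_{d,l}(1-y^lQ^d)^{-m_{l,d}}$ with integers $m_{l,d}$. Then $\sum_l m_{l,d}y^l$ is a symmetric Laurent polynomial, hence an integer polynomial in $2-y-y^{-1}=(2\sin(\lambda/2))^2$. Its coefficients are the $n^{(k)}_{g,d}$.
\end{proof}

We need these invariants in a form that involves no torus. The construction is similar to that of the branch divisor in \cite{FP}.

\begin{lemma}\label{lemma: B}
There is a vector bundle $B$ on $M_g(\Sigma,d)$ with class $-W-W^\vee$ in K--theory. Its rank equals the virtual dimension, and
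\[
N^{(k)}_{g,d}=(-1)^{\rk W}\int_{[M_g(\Sigma,d)]^{\vir}}e(B).
\]
\end{lemma}
\begin{proof}
Multiplication by $df$ is a map $f^*L\to\omega_\pi\otimes f^*L^{-1}$. Let $B$ be the derived direct image of its cone. By Serre duality its class is $-W-W^\vee$.

At a point $f:C\to\Sigma$, the cohomology of $B$ in degree $-1$ is the kernel of
\[
H^0(C,f^*L)\to H^0(C,\omega_C\otimes f^*L^{-1}),
\]
and the cohomology in degree $1$ is dual to the same kernel. A section in the kernel vanishes on all components that are not contracted. On a connected contracted subcurve $f^*L$ is trivial, so the section is constant there. As $C$ is connected, the section is zero. Thus $B$ is a vector bundle.

Its rank is $-2\chi(f^*L)=2g-2-d(2k-2)$, which is the virtual dimension. Finally, $e_t(-W)e_{-t}(-W)=(-1)^{\rk W}e_t(B)$, and only the top Chern class of $B$ contributes to the integral.
\end{proof}

\section{Kawasaki's formula at a prime}\label{section: Kawasaki}

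Let $V$ be a perfect complex with an action of a finite cyclic group generated by $\gamma$, acting trivially on the base. Decompose it as $\bigoplus_\zeta V_\zeta$ by the eigenvalues of $\gamma$, and write $V^\gamma=V_1$. Put
\[
\ch_\gamma(V):=\sum_\zeta\zeta\ch(V_\zeta),\qquad
\Theta(V):=\td(V^\gamma)\prod_{\zeta\ne1}\ \prod_{x}\frac{1}{1-\zeta^{-1}e^{-x}},
\]
where $x$ runs over the Chern roots of $V_\zeta$. The class $\Theta$ is multiplicative.

Let $Y$ be a target and $M=M_g(Y,\beta)$. The inertia stack $IM$ parametrizes the pairs $(f,\gamma)$ with $\gamma$ an automorphism of $f$. The $\gamma$--fixed part of the obstruction theory of $M$ defines a class $[IM]^{\vir}$.

The stack $M$ is a quotient stack \cite{AGOT} with projective coarse space. So it has the resolution property and embeds into a smooth proper Deligne--Mumford stack \cite[Section~5]{K}. Passing to Grassmann bundles, we may assume that any given vector bundles on $M$ extend to this ambient stack. Hence the virtual Kawasaki formula applies.

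\begin{theorem}[\cite{T}]\label{theorem: Kawasaki}
For every class $\Xi$ in the Grothendieck group $K^0(M)$ of vector bundles,
\[
\chi(M,\cO^{\vir}\otimes\Xi)=\int_{[IM]^{\vir}}\ch_\gamma(\Xi)\,\Theta(T^{\vir}).
\]
\end{theorem}

The left hand side is an integer. Denote by $I_pM\subset IM$ the open and closed substack where the order of $\gamma$ is a power of $p$. This includes $\gamma=1$.

\begin{proposition}\label{prop: p-part}
For every $\Xi\in K^0(M)$ we have
\[
\int_{[I_pM]^{\vir}}\ch_\gamma(\Xi)\,\Theta(T^{\vir})\in\Zp .
\]
\end{proposition}
\begin{proof}
Being a quotient stack, $M$ has a vector bundle $V$ on which all stabilizers act faithfully. Choose $l$ and $m$, with $p\nmid m$, such that the orders of all stabilizers divide $p^lm$. Put
\[
\phi(t):=\frac1m\sum_{j=0}^{m-1}t^{jp^l}.
\]
At a $p^lm$--th root of unity $\zeta$ we have $\phi(\zeta)=1$ if $\zeta^{p^l}=1$, and $\phi(\zeta)=0$ otherwise.

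Express the symmetric polynomial $\prod_{i=1}^{\rk V}\phi(t_i)$ through the elementary symmetric functions, and substitute the exterior powers of $V$ for them. This gives $u\in K^0(M)\otimes\ZZ[1/m]$. The degree zero term of $\ch_\gamma(u)$ is $1$ on $I_pM$ and $0$ on its complement. For $n$ large, the class $v=1-(1-u^n)^n$ therefore has $\ch_\gamma(v)=1$ on $I_pM$ and $\ch_\gamma(v)=0$ on the complement. By Theorem~\ref{theorem: Kawasaki} the integral in question equals $\chi(M,\cO^{\vir}\otimes\Xi\otimes v)\in\ZZ[1/m]$.
\end{proof}

\section{Coverings of a twisted curve}\label{section: coverings}

In this section we show that $I_pM$ is fibred over $\cK(Y)$, and that the fibre over a map $D\to Y$ depends only on the curve $D$.

\subsection{Quotient and stabilization}
Here $Y$ may be a target or a family of twisted curves. We use the following result of Abramovich and Vistoli, in which the curves need not be balanced.

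\begin{proposition}[{\cite[Proposition~9.1.1]{AV}}]\label{prop: stabilization}
A family of non--constant maps $D'\to Y$ from twisted curves factors as $D'\to D\to Y$, where $D\to Y$ is a twisted stable map and $|D'|\to|D|$ is the usual contraction of unstable rational trees. The factorization is unique up to a unique isomorphism.
\end{proposition}

We call $D\to Y$ the \emph{stabilization} of $D'\to Y$.

Let $f:C\to Y$ be a family of non--constant balanced twisted stable maps, and $\gamma$ an automorphism of $p$--power order. Put $\Gamma=\langle\gamma\rangle$. For an \'etale chart $U\to Y$, the group $\Gamma$ acts on the algebraic space $C_U=C\times_YU$. The quotients $C_U/\Gamma$ are flat families of nodal curves, and their formation commutes with base change. They glue to a stack $C/\gamma$ with a representable map to $Y$.

\begin{lemma}\label{lemma: quotient}
The stack $C/\gamma$ is a $p$--balanced twisted curve. Let $D\to Y$ be the stabilization of $C/\gamma\to Y$, and $q:C\to D$ the induced map. Then $D$ is $p$--balanced and
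\begin{equation}\label{eq: projection}
(Rq_*\cO_C)^\gamma=\cO_D .
\end{equation}
\end{lemma}
\begin{proof}
It is enough to work on a geometric fibre.

{\bf Step 1: the quotient.} Write $Y$ locally as $[U/G]$ with $p\nmid|G|$. The orders of $G$ and $\Gamma$ are coprime, so the stabilizer of a point $c\in C_U$ in $G\times\Gamma$ is a product $G_c\times\Gamma_c$. It follows that $C\to C/\gamma$ preserves stabilizers.

Let $c$ be a node with $G_c=\mu_r$ and $r>1$. The group $\Gamma_c$ commutes with $\mu_r$. It could exchange the branches only for $r=p=2$, which is excluded. So it acts on the branches through characters of some orders $m_1,m_2$, both powers of $p$. The quotient is a node with coordinates $x^{m_1},y^{m_2}$, on which $\mu_r$ acts by $(\zeta^{m_1},\zeta^{-m_2})$. This node is $p$--balanced.

{\bf Step 2: the contraction.} The map $\kappa:C/\gamma\to D$ is representable. A representable birational map of smooth orbifold curves that is bijective on points is an isomorphism. So $\kappa$ is an isomorphism on the normalization of each component that it does not contract, and it is an isomorphism away from the contracted trees.

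A tree over a smooth point of $D$ has no twisted points. Consider a tree $T$ over a node with stabilizer $\mu_r$. Its preimage $\widetilde T$ over the chart $\{xy=0\}$ is a $\mu_r$--torsor over $T$, with faithful monodromy at each twisted point. On a rational component the product of the monodromies is trivial. Removing leaves one at a time, we see that all twisted points lie on the chain joining the two branches, and that the two monodromies on each component of this chain are inverse to each other.

The ends of the chain have stabilizer $\mu_r$. Hence $\widetilde T$ consists of a chain of totally ramified cyclic covers of $\PP^1$ and of $r$ copies of each side tree. It is a tree of rational curves, so $R\kappa_*\cO=\cO_D$. This gives \eqref{eq: projection}. The tangent characters at the two ends of each component of the chain are inverse to each other, and the nodes of the chain are $p$--balanced. Therefore the node of $D$ is $p$--balanced too.
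\end{proof}

\subsection{The stack of $p$--coverings}

\begin{definition}
A \emph{$p$--covering} of genus $g$ of a twisted curve $D$ is a non--constant balanced twisted stable map $q:C\to D$ of genus $g$, together with an automorphism $\gamma$ of $q$ of $p$--power order, such that the stabilization of $C/\gamma\to D$ is an isomorphism onto $D$.
\end{definition}

Let $\fB_g$ be the stack of $p$--coverings of genus $g$, and let $\rho:\fB_g\to\fM$ send a covering to $D$. By Lemma~\ref{lemma: quotient} the curve $D$ is $p$--balanced and \eqref{eq: projection} holds. In particular $D$ has genus at most $g$.

Let $\fN$ be the stack of balanced twisted curves $C$ with an automorphism $\gamma$ of $p$--power order. It is smooth with tangent complex $\cT_C^\gamma$, because taking invariants is exact.

\begin{lemma}\label{lemma: stack}
The map $\rho$ is of Deligne--Mumford type. It is proper on the part of $\fB_g$ where the order of $\gamma$ is fixed. The forgetful map $\fB_g\to\fN$ is \'etale, so $\fB_g$ is smooth.
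\end{lemma}
\begin{proof}
Let $\cD\to S$ be a family of twisted curves, and $\cK(\cD/S)$ the stack of twisted stable maps to its fibres. The isomorphisms form an open substack of $\cK(\cD/S)$. This substack is isomorphic to $S$, so it is also closed. Quotient and stabilization are defined in families. Hence $\fB_g\times_\fM S$ is open and closed in the inertia stack of $\cK(\cD/S)$. The degree of $q$ over a component of $D$ divides the order of $\gamma$. The first two claims now follow from \cite[Theorem~1.4.1]{AV}.

Fix a deformation of $(C,\gamma)$. The deformations of $D$ together with the invariant map $q$ are governed by the cone of
\[
\RHom(\Omega_D,\cO_D)\to\RHom(Lq^*\Omega_D,\cO_C)^\gamma
\]
(cf. \cite[Chapter~III]{I}). This map is an isomorphism by \eqref{eq: projection}, which gives the last claim.
\end{proof}

As a map of Deligne--Mumford type between smooth stacks, $\rho$ has a refined pull--back $\rho^!$. It commutes with proper push--forward, with Chern classes and with other refined pull--backs \cite[Section~4]{M}.

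\begin{proposition}\label{prop: cartesian}
For every target $Y$ there is a Cartesian square
\[
\begin{CD}
\coprod_\beta I_pM_g(Y,\beta) @>{\sigma}>> \cK(Y)\\
@VVV @VVV\\
\fB_g @>{\rho}>> \fM ,
\end{CD}
\]
and $\sum_\beta[I_pM_g(Y,\beta)]^{\vir}=\rho^![\cK(Y)]^{\vir}$.
\end{proposition}
\begin{proof}
Given $(f,\gamma)$, let $\bar f:D\to Y$ be the stabilization of $C/\gamma\to Y$, so that $f=\bar fq$. The map $q$ is representable and stable because $f$ is. Since $\bar f$ is representable, the quotient $C/\gamma$ is the same whether formed over $D$ or over $Y$. So $(q,\gamma)$ is a $p$--covering.

Conversely, take a $p$--covering $(q,\gamma)$ of $D$ and a twisted stable map $\bar f:D\to Y$. The map $f=\bar fq$ is representable. To see that it is stable, let $C'$ be a component contracted by $f$. If $q$ contracts $C'$, there is nothing to check. Otherwise $C'$ maps onto a component $D'$ contracted by $\bar f$. Every branch of a node on $D'$ lifts to a branch of a node on $C'$, and the geometric genus of $C'$ is at least that of $D'$. So $C'$ is stable because $D'$ is. The two constructions are inverse to each other by the uniqueness in Proposition~\ref{prop: stabilization}.

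Relative to $\fN$, the fixed part of the obstruction theory is the obstruction theory of invariant maps, given by $(R\pi_*f^*T_Y)^\gamma$. By Lemma~\ref{lemma: stack} we may replace $\fN$ by $\fB_g$. By \eqref{eq: projection} and the projection formula, every vector bundle $E$ on $Y$ satisfies
\begin{equation}\label{eq: fixed part}
(R\pi_*f^*E)^\gamma=\sigma^*R\pi_*\bar f^*E .
\end{equation}
So the obstruction theory of the left vertical arrow is pulled back from that of the right one. The equality of the virtual classes follows (cf. \cite[Section~7]{BF}, \cite[Section~4]{M}).
\end{proof}

\subsection{Universal coefficients}
A $p$--covering has a positive degree over each component of $D$. In a family, $q$ is finite and flat over the generic points of all fibres, so the set of these degrees is locally constant on $\fB_g$. Let $\fB_g^d$ be the open and closed part where all the degrees equal $d$, and $\fB_g^*$ the part where they are not all equal. The map $\fB^d_g\to\fM$ is proper, because stable maps of fixed genus and degree have automorphisms of bounded order.

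For a twisted curve $D$, denote the fibres by $\fB^d_g(D)$ and $\fB_g^*(D)$. They carry virtual classes obtained by applying $\rho^!$ to $[\Spec\CC]$. For a vector bundle $E$ on $D$, define a class on these fibres by
\[
\theta(E):=\Theta\big(\cT_C+R\pi_*q^*E\big).
\]

\begin{lemma}\label{lemma: universal}
Let $D$ be balanced of genus $h$, and let $E$ have rank three and degree zero.
\begin{description}
\item[(a)] $[\fB_g^*(D)]^{\vir}=0$.
\item[(b)] The number $c(g,h,d):=\int_{[\fB_g^d(D)]^{\vir}}\theta(E)$ depends only on $g,h,d$ and $p$.
\item[(c)] $c(g,g,1)=1$, and $c(g,h,d)=0$ for $h>g$.
\end{description}
\end{lemma}
\begin{proof}
Since $D$ is balanced, it is the fibre at $0$ of a family $\cD\to S$ over a smooth connected curve whose other fibres are smooth. Vector bundles on a twisted curve are unobstructed, so we may assume that $E$ extends to $\cD$. The virtual class over a point $s\in S$ is the Gysin restriction of $\rho^![S]$ to the fibre over $s$.

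A smooth connected curve has one component. So $\fB_g^*\times_\fM S$ is supported over $0$. The Gysin restriction to $0$ of a cycle supported over $0$ vanishes, because the normal bundle of $0\in S$ is trivial. This proves (a).

The stack $\fB_g^d\times_\fM S$ is proper over $S$, so the integral in (b) does not depend on $s$. We may thus assume that $D$ is smooth. The stack of smooth curves of genus $h$ with a bundle of rank three and degree zero is connected. The same argument, applied to families in this stack, proves (b).

A stable map of degree one and genus $g$ to a smooth curve of genus $g$ is an isomorphism, and then $\gamma=1$. So $\fB_g^1\to\fM$ is an isomorphism over the smooth curves of genus $g$, and $c(g,g,1)=1$. For $h>g$ the fibre is empty.
\end{proof}

\begin{proposition}\label{prop: universal}
Let $Y$ be a target and $E$ a vector bundle of rank three on $Y$ with trivial determinant. For all $h$ and $\beta'\ne0$ let $z_{h,\beta'}$ be a zero--cycle class on $M_h(Y,\beta')$. Denote by $Z$ the part of $\rho^!\sum z_{h,\beta'}$ lying on $I_pM_g(Y,\beta)$. Then
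\[
\int_Z\Theta\big(\cT_C+R\pi_*f^*E\big)=\sum_{d\beta'=\beta}\ \sum_{h\le g}c(g,h,d)\deg z_{h,\beta'} .
\]
\end{proposition}
\begin{proof}
Only finitely many $(h,\beta')$ contribute, and both sides are linear. So we may assume that the cycle is the push--forward of $[\Spec\CC]$ along one point $\bar f:D\to Y$ of $M_h(Y,\beta')$. Its image under $\rho^!$ is the push--forward of the virtual class of the fibre $\fB_g(D)$. On this fibre the integrand is $\theta(\bar f^*E)$. The part $\fB_g^*(D)$ contributes nothing by Lemma~\ref{lemma: universal}(a). The part $\fB_g^d(D)$ consists of maps of class $d\beta'$ and contributes $c(g,h,d)$.
\end{proof}

\section{Proof of the main theorem}\label{section: proof}

We show that $X$ and the local curves satisfy the same congruences.

\subsection{The congruence for an orbifold}

\begin{proposition}\label{prop: congruence X}
If $p$ is ordinary for $X$, then for all $g$ and $\beta\ne0$
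\[
\sum_{d\beta'=\beta}\ \sum_{h\le g}c(g,h,d)\,N_{h,\beta'}\in\Zp .
\]
\end{proposition}
\begin{proof}
By Proposition~\ref{prop: p-part} with $\Xi=1$, the integral of $\Theta(T^{\vir})$ over $[I_pM_g(X,\beta)]^{\vir}$ lies in $\Zp$. We compute it by Proposition~\ref{prop: cartesian}.

The types of the unbalanced nodes are locally constant on $\cK(X)$. Over a component where the curve is not $p$--balanced, the fibre product is empty. A component where the curve is $p$--balanced but not balanced has negative virtual dimension by Lemma~\ref{lemma: dimension}, so its virtual class is zero. What remains are the zero--cycles $z_{h,\beta'}=[M_h(X,\beta')]^{\vir}$. Apply Proposition~\ref{prop: universal} with $E=T_X$.
\end{proof}

\subsection{The congruence for a local curve}

\begin{proposition}\label{prop: congruence local}
For all $k,g\ge0$ and $m\ge1$
\[
\sum_{d\mid m}\ \sum_{h\le g}c(g,h,d)\,N^{(k)}_{h,m/d}\in\Zp .
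\]
\end{proposition}
\begin{proof}
On $M=M_g(\Sigma,m)$ consider the class
\[
\Xi:=(-1)^{\rk W}\det W\otimes\sum_i(-1)^i\Lambda^iB^\vee .
\]
The sum is finite by Lemma~\ref{lemma: B}, so $\Xi\in K^0(M)$. The following two identities are checked on Chern roots:
\begin{align*}
&\ch_\gamma\Big(\sum_i(-1)^i\Lambda^iB^\vee\Big)=e(B^\gamma)\,\Theta(B)^{-1}=e(B^\gamma)\,\Theta(W)\,\Theta(W^\vee),\\
&\ch_\gamma(\det W)\,\Theta(W^\vee)=(-1)^{\rk W-\rk W^\gamma}\,\Theta(W).
\end{align*}
Put $E=T_\Sigma\oplus L\oplus L$. It has trivial determinant, and we get
\[
\ch_\gamma(\Xi)\,\Theta(T^{\vir})=(-1)^{\rk W^\gamma}e(B^\gamma)\,\Theta\big(\cT_C+R\pi_*f^*E\big).
\]

By \eqref{eq: fixed part} we have $W^\gamma=\sigma^*W$. So the vector bundles $B^\gamma$ and $\sigma^*B$ have the same class in K--theory, and hence the same Euler class. By Proposition~\ref{prop: cartesian}, the cycle $(-1)^{\rk W^\gamma}e(B^\gamma)\cap[I_pM]^{\vir}$ is therefore obtained by applying $\rho^!$ to the zero--cycles
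\[
z_{h,m'}=(-1)^{\rk W}e(B)\cap[M_h(\Sigma,m')]^{\vir}.
\]
Their degrees are $N^{(k)}_{h,m'}$ by Lemma~\ref{lemma: B}. The claim follows from Propositions~\ref{prop: p-part} and~\ref{prop: universal}.
\end{proof}

\subsection{Comparison}
Equation \eqref{eq: GV} has the form
\[
N_{g,\beta}=\sum_{d\beta'=\beta}\ \sum_{h\le g}b(g,h,d)\,n_{h,\beta'},\qquad b(g,g,1)=1,
\]
with coefficients independent of the target. Substitute it into Propositions~\ref{prop: congruence X} and~\ref{prop: congruence local}. We obtain numbers $\tilde c(g,h,d)$, with $\tilde c(g,g,1)=1$, such that
\begin{align}
&\sum_{d\beta'=\beta}\ \sum_{h\le g}\tilde c(g,h,d)\,n_{h,\beta'}\in\Zp,\label{eq: final X}\\
&\sum_{d\mid m}\ \sum_{h\le g}\tilde c(g,h,d)\,n^{(k)}_{h,m/d}\in\Zp .\label{eq: final local}
\end{align}

We first show by induction on $m$ that $\tilde c(g,k,m)\in\Zp$ for all $k\le g$. By Corollary~\ref{corollary: local}, the terms of \eqref{eq: final local} with $d=m$ add up to $\tilde c(g,k,m)$. The terms with $d<m$ lie in $\Zp$ by the same corollary and the induction assumption. This proves the claim.

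The sum \eqref{eq: final X} is now $n_{g,\beta}$ plus a $\Zp$--linear combination of numbers $n_{h,\beta'}$. In each of them either $\beta'$ has smaller degree than $\beta$ with respect to an ample class, or $\beta'=\beta$ and $h<g$. Induction on the degree and then on the genus gives $n_{g,\beta}\in\Zp$. Theorem~\ref{theorem: main} is proved. \qed

\section{Example}\label{section: example}

Denote by $v_p$ the $p$--adic valuation.

\begin{theorem}\label{theorem: example}
There is a projective Calabi--Yau orbifold $X$ with a single orbifold point, of type $\frac13(1,1,1)$, and a curve class $\ell$ such that
\[
n_{0,3\ell}=\frac1{36},\qquad v_p\big(n_{0,(p+1)\ell}\big)=-2\quad\text{for every prime } p\equiv2\pmod3 .
\]
Consequently a prime divides the denominator of some $n_{g,\beta}$ if and only if it is not ordinary for $X$.
\end{theorem}

The two non--trivial elements of the stabilizer have ages $1$ and $2$. So the ordinary primes are exactly those congruent to $1$ modulo $3$, and the last sentence follows from the first one and Theorem~\ref{theorem: main}.

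\subsection{The orbifold}
Let $\CC^*$ act on $\CC^4$ with weights $(1,3,-2,-2)$, and put
\[
X^\circ:=\big[(\CC^4\setminus\{x_1=x_2=0\})/\CC^*\big].
\]
This is the total space of $\cO(-2)^{\oplus2}$ over $P=\PP(1,3)$. It has one orbifold point, of type $\frac13(1,1,1)$. The rays of its fan are
\[
(-1,-1,1),\quad(1,1,1),\quad(1,0,1),\quad(0,1,1).
\]
So contracting $P$ gives the anticanonical cone over the Hirzebruch surface $\FF_1$.

Let $\varpi:V\to\FF_1$ be a smooth Calabi--Yau Weierstrass fibration with zero section $S$. The fibrewise exponential map identifies an analytic neighbourhood of $S$ with a neighbourhood of the zero section in $K_{\FF_1}$. The divisor $S-\varpi^*K_{\FF_1}$ is nef and big, and it has degree zero exactly on the curves in $S$. By the base point free theorem it contracts $S$ to a point of a projective variety $V_0$. Near this point $V_0$ is the cone above. Replace this neighbourhood by its preimage in $X^\circ$, and call the result $X$.

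The preimage under $\varpi$ of a toric ruling of $\FF_1$ gives a divisor on $X$ that is $\{x_3=0\}$ near $P$. It is negative on $P$, so $|X|\to V_0$ is projective. We have $X\setminus P\cong V\setminus S$, so $\omega_X$ is trivial. Thus $X$ is a projective Calabi--Yau orbifold.

Let $\ell=[|P|]$. A curve with a multiple in $\ZZ\ell$ is contracted in $V_0$ and so lies in $P$. Hence $N_k:=N_{0,k\ell}$ is the corresponding invariant of $X^\circ$, and \eqref{eq: GV} gives
\begin{equation}\label{eq: Moebius}
n_{0,k\ell}=\sum_{d\mid k}\mu(d)\,d^{-3}N_{k/d},
\end{equation}
where $\mu$ is the M\"obius function.

\subsection{The genus zero invariants}
Let $u_i$ be the torus equivariant class of $\{x_i=0\}$. Let $\mathbf 1_0,\mathbf 1_1,\mathbf 1_2$ be the units of the sectors of ages $0,1,2$, with the index read modulo $3$. For $k,j\ge0$ put
\[
(D_1,D_2,D_3,D_4)=\Big(\frac{k-j}3,\ k,\ -\frac{2k+j}3,\ -\frac{2k+j}3\Big).
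\]
Let $w$ be the Novikov variable of $\ell$. The $I$--function of $X^\circ$, extended by the sector of age one, is
\[
I=z\sum_{k,j\ge0}\frac{w^kx^j}{j!\,z^j}\prod_{i=1}^4
\frac{\prod_{b\le0,\ b\in D_i+\ZZ}(u_i+bz)}{\prod_{b\le D_i,\ b\in D_i+\ZZ}(u_i+bz)}\ \mathbf 1_{j-k}.
\]
The mirror theorem of \cite{CCIT} states that $I(-z)$ lies on Givental's cone of $X^\circ$. In particular, if $I=z+\mathbf t+O(z^{-1})$, then $I$ is the $J$--function at $\mathbf t$. Expanding, we find
\[
I=z+\tau\,\mathbf 1_1+z^{-1}\big(F\,u_3u_4+\text{twisted classes}\big)+O(z^{-2}).
\]
Here $\tau=\sum t_{k,j}w^kx^j$ and $F=\sum f_{k,j}w^kx^j$, with the non--zero coefficients
\begin{align*}
t_{k,j}&=\frac{R(D_1)R(D_3)^2}{k!\,j!}, && j-k\equiv1 \pmod 3,\\
f_{k,j}&=\frac{\big((-D_3-1)!\big)^2}{D_1!\,k!\,j!}, && j\equiv k \pmod 3,\quad j\le k,\quad k\ge1,
\end{align*}
where $R(D):=\Gamma(2/3)/\Gamma(1+D)$. Explicitly,
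\begin{equation}\label{eq: R}
R(D)=\prod_{\substack{0<b\le3D\\ b\equiv2\ (3)}}\frac3b\quad(D>0),\qquad
R(D)=\prod_{\substack{0<b<-3D\\ b\equiv1\ (3)}}\Big(-\frac b3\Big)\quad(D<0).
\end{equation}
The first terms are
\[
\tau=x+\frac{w^2}{12}+\dots,\qquad F=wx+\frac{w^3}6+\dots .
\]

Let $x(w)=\sum_{n\ge2}\xi_nw^n$ be the solution of $\tau=0$. After this substitution $I$ is the $J$--function at $0$. Pair its coefficient of $z^{-1}$ with $c_1(\cO(1))$, which has degree $1/3$ on $P$. The divisor equation gives
\begin{equation}\label{eq: mirror}
\sum_{k\ge1}k\,N_k\,w^k=F(w,x(w)).
\end{equation}
We have $\xi_2=-1/12$. Hence $N_1=N_2=0$ and $n_{0,3\ell}=N_3=1/36$.

\subsection{The denominators}
Let $p\equiv2\pmod3$. By \eqref{eq: R}, both $t_{k,j}$ and $f_{k,j}$ lie in $\Zp$ when $k,j<p$. Consider
\[
t_{p,0}=\frac{R(p/3)\,R(-2p/3)^2}{p!}.
\]
The product for $R(p/3)$ contains the factor $3/p$. The product for $R(-2p/3)$ has no factor divisible by $p$, since $p\not\equiv1\pmod 3$. So $v_p(t_{p,0})=-2$.

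The equation $\tau=0$ expresses $\xi_n+t_{n,0}$ as an integer polynomial in the $\xi_{n'}$ with $n'<n$ and the $t_{k,j}$ with $j\ge1$ and $k+2j\le n$. Therefore
\[
\xi_n\in\Zp\quad(n<p),\qquad v_p(\xi_p)=-2 .
\]
By \eqref{eq: mirror} we get $N_k\in\Zp$ for $k<p$, and
\[
(p+1)N_{p+1}\equiv\xi_p+f_{p+1,0}\pmod{\Zp}.
\]
Since $v_p(f_{p+1,0})\ge-1$, we have $v_p(N_{p+1})=-2$. For $k=p+1$ all the other terms of \eqref{eq: Moebius} lie in $\Zp$. This proves Theorem~\ref{theorem: example}. \qed

\begin{remark}
The next invariant is $N_6=1103/(2^7\cdot3^5\cdot5^2)$. At an ordinary prime the integrality comes from cancellation. For $p=7$, exactly two terms in the coefficient of $w^9$ in \eqref{eq: mirror} are not $7$--integral. They are $f_{9,0}=5/756$ and $f_{7,1}\xi_2=-1/210$, and their sum is $1/540$.
\end{remark}

\end{document}
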